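# Isomorphism and Kakutani equivalence of ergodic systems are complete orbit equivalence relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of the two classical classification problems of ergodic theory. Isomorphism and Kakutani equivalence of ergodic transformations are both Borel bireducible with the complete orbit equivalence relation of Polish group actions. This already holds for ergodic area-preserving $C^\infty$ diffeomorphisms of $\mathbb T^2$, and for $K$-automorphisms of entropy $\log 2$. In particular, a conjecture of Sabok is true. We also show that every Polish group is a quotient of a closed subgroup of the unitary group.

## 1. Introduction

Write $T\cong S$ for isomorphism of probability-preserving transformations. Ergodic $T$ and $S$ are *Kakutani equivalent*, written $T\sim S$, if they have isomorphic first-return maps to sets of positive measure.

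An equivalence relation $E$ is *Borel reducible* to $F$ if there is a Borel map $f$ with $xEy\Leftrightarrow f(x)Ff(y)$. Among the orbit equivalence relations of Borel actions of Polish groups there is a *complete* one, $E_{\rm grp}$, to which all the others reduce. Isometry of Polish metric spaces is bireducible with $E_{\rm grp}$ [Cl, GaK].

### Previous results

Isomorphism of ergodic transformations is not classifiable by countable structures (Hjorth [Hj], Foreman–Weiss [FW1]). It is not Borel (Foreman–Rudolph–Weiss [FRW]), and graph isomorphism reduces to it (see [Fo]). Foreman and Weiss [FW3] proved non-Borelness for diffeomorphisms of $\mathbb T^2$, using a functor from odometer-based systems to circular systems.

Gerber and Kunde [GK1] showed that this functor does not respect Kakutani equivalence. They later proved that Kakutani equivalence is not Borel, even for diffeomorphisms [GK2], and that neither relation is Borel on $K$-automorphisms [GK3].

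These results do not locate either relation in the reducibility hierarchy. The problem list [B+] contains the following.

- Sabok's conjecture that conjugacy in $\operatorname{Aut}(\mu)$ is complete (§4.1), and the same question for ergodic transformations (§1.3).
- Where does Kakutani equivalence lie, and does it reduce to an $S_\infty$-action (§1.4)?
- Does isomorphism of $K$-automorphisms reduce to an $S_\infty$-action (§1.3)?
- Are Kakutani classes Borel (§2.2)?

The topological analogue of the first problem, for minimal compact systems, was recently solved in [D+].

### New results

**Theorem A.** *Let $E$ be the orbit equivalence relation of a Borel action of a Polish group. There are Borel maps $x\mapsto f_x$ and $x\mapsto K_x$, where $f_x$ is an ergodic, zero-entropy, area-preserving $C^\infty$ diffeomorphism of $\mathbb T^2$ and $K_x$ is a $K$-automorphism of entropy $\log2$, such that*
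$$xEy\iff f_x\cong f_y\iff f_x\sim f_y\iff K_x\cong K_y\iff K_x\sim K_y .$$

**Theorem B.** *Isomorphism and Kakutani equivalence of ergodic transformations are Borel bireducible with $E_{\rm grp}$, and hence with each other. So are their restrictions to the two classes in Theorem A. Every Kakutani class is Borel.*

Since $E_{\rm grp}$ does not reduce to an $S_\infty$-action, this answers all the questions listed above.

The first step of the proof also answers a question of Kechris. Gao and Pestov [GP] proved the abelian case.

**Theorem C.** *Every Polish group is a topological quotient of a closed subgroup of $U(\ell^2)$ with the strong operator topology.*

### Method

Theorem A is a composition of three reductions:
$$\text{metric spaces}\ \to\ \text{measure classes}\ \to\ \text{actions of a locally finite group}\ \to\ \text{transformations}.$$
The first (§2) combines a Fraïssé construction, suggested by spaces with walls, with an Elliott-style approximate intertwining. The second (§3) uses Toffoli-type gates and represents a measure class by a random countable set, as in [Ts]. The third (§§4–6) uses Feldman's patterns [Fe], the Anosov–Katok method [AK], and the idea of the Mackey range of a cocycle. The upper bound for Kakutani equivalence is proved in §7.

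## 2. From metric spaces to measure classes

Let $V=\mathbb N\times\{0,1\}$, and let $\mathcal C$ be the Cantor space of subsets of $V\times\mathbb N$. Permutations of $V$ act on $\mathcal C$. For probability measures on $\mathcal C$, write $\sigma\approx\sigma'$ if $h_*\sigma$ and $\sigma'$ have the same null sets for some permutation $h$ of $V$.

**Theorem 2.1.** *$E_{\rm grp}$ is Borel reducible to $\approx$.*

We reduce isometry of Polish metric spaces $(X,d)$, each given with an enumerated countable dense set $D$. Replacing $d$ by $d/(2+2d)$, we assume $d\le1/2$.

### Frames

A *frame* $A=(W,w,Z,\ell)$ consists of:

- a finite set $W$ of *walls*, with weights $w:W\to\mathbb Q\cap(0,1]$;
- a nonempty family $Z$ of subsets of $W$, called *points*;
- for each nonempty $S\subseteq W$, a *label* $\ell(S)$, which is $\mathbb R$ or an open interval with rational endpoints.

Put $w(S)=\sum_{e\in S}w(e)$. A *realization* of $A$ in $D$ is a map $\pi:Z\to D$ such that, for all $z\ne z'$,
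$$d(\pi z,\pi z')<w(z\triangle z'),\qquad d(\pi z,\pi z')\in\ell(z\triangle z').\tag{2.1}$$
These conditions are open, so a small perturbation of a realization is a realization.

An *embedding* $f:A\to B$ is a pair $(\iota,c)$, where $\iota:W_A\to W_B$ is an injection preserving weights and labels, $c\subseteq W_B$, and
$$f(z):=\iota z\triangle c\in Z_B\quad(z\in Z_A),\qquad \iota^{-1}(z\triangle c)\in Z_A\quad(z\in Z_B).$$
Embeddings compose by $(\iota',c')(\iota,c)=(\iota'\iota,\iota'c\triangle c')$. An embedding is an *inclusion* if $\iota$ is an inclusion and $c=\emptyset$. An embedding of realized frames must also satisfy $\pi_Bf=\pi_A$.

**Lemma 2.2.** *Any two embeddings $A\to B$ and $A\to C$ of frames realized in $D$ can be amalgamated.*

*Proof.* After renaming walls and translating $Z_B$ and $Z_C$, we may assume that both embeddings are inclusions and $W_B\cap W_C=W_A$. Take the unions of the walls, points, labels and realizations. Give all remaining sets of walls the label $\mathbb R$. Both $B$ and $C$ are included in this frame.

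It remains to check (2.1) for $z\in Z_B\setminus Z_A$ and $z'\in Z_C\setminus Z_A$. Each of these points contains a wall outside $W_A$, so $\ell(z\triangle z')=\mathbb R$. With $z_0=z\cap W_A$ and $z_0'=z'\cap W_A$,
$$w(z\triangle z')=w(z\triangle z_0)+w(z_0\triangle z_0')+w(z_0'\triangle z')>d(\pi z,\pi z').\qquad\square$$

Consider a chain of inclusions $A_0\subseteq A_1\subseteq\cdots$ of frames realized in $D$, with $W_0=\emptyset$ and $\bigcup W_n=\mathbb N$. Call it *rich* if every embedding of realized frames $A_n\to C$ can be followed by an embedding of realized frames $C\to A_m$ so that the composite is the inclusion.

Rich chains exist and can be chosen in a Borel way. List all finite codes for pairs $(n,A_n\to C)$, each infinitely often. At step $m$, apply Lemma 2.2 to the $m$-th code if it is valid and $n\le m$. Validity involves only finitely many inequalities on $d$.

For a rich chain put $Z=\bigcup Z_n$ and
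$$\widehat Z=\{z\subseteq\mathbb N: z\cap W_n\in Z_n\text{ for all }n\},\qquad \overline Z=\{z\in\widehat Z:w(z)<\infty\}.$$
Then $\widehat Z$ is the closure of $Z$ in the product topology, and $\overline Z$ is its completion in the metric $w(z\triangle z')$. The realization extends to a 1-Lipschitz map $\pi:\overline Z\to X$.

We have $\pi(Z)=D$. Indeed, one can always add a wall $e$ of weight 1 and a point $\{e\}$, realized anywhere in $D$.

An *equivalence* between two rich chains is a bijection $J:\overline Z\to\overline Z{}'$ of the form $Jz=\iota z\triangle c$, where $\iota$ is a permutation of $\mathbb N$ preserving weights and labels, and $w'(c)<\infty$.

**Proposition 2.3.**

1. *Rich chains realized in dense subsets $D,D'$ of the same space $X$ admit an equivalence $J$ with $\pi'J=\pi$.*
2. *If rich chains for $X$ and $X'$ are equivalent, then $X$ and $X'$ are isometric.*

*Proof.* (1) The *error* of a frame embedding $f:A_n\to A'_m$ is $\max_z d(\pi'fz,\pi z)$. Suppose the error is less than a rational $t\le1$. We claim that there is a frame embedding $g:A'_m\to A_{n'}$, with $n'>n$ and error less than $t/2$, such that
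$$gf=(\mathrm{id},\{e\})\quad\text{for a wall $e$ of weight $t$.}\tag{2.2}$$

Perturb $\pi'$ on $A'_m$ by less than $t/2$ to a realization $\tilde\pi$ in $D$, keeping $d(\tilde\pi fz,\pi z)<t$. Form the *prism* over $A_n$: add a wall $e$ of weight $t$ and all points $z\cup\{e\}$ with $z\in Z_n$, and let all new labels be $\mathbb R$. Realize the bottom by $\pi$ and the top by $\tilde\pi f$. The triangle inequality gives (2.1).

Amalgamate the prism with $(A'_m,\tilde\pi)$, identifying its top with the image of $f$. Apply richness to the embedding of $A_n$ as the bottom. Restricting the resulting embedding to $A'_m$ gives $g$, and proves the claim.

Start with $f_0:A_0\to A'_0$ and $t=1$, and apply the claim alternately in the two directions. We obtain embeddings $f_k=(\iota_k,c_k)$ of error less than $2^{-k}$. By (2.2), the maps $\iota_{2k}$ and $\iota_{2k+1}$ increase to mutually inverse permutations $\iota$ and $\iota^{-1}$. Also $c_{k+1}\triangle\iota_{k+1}c_k$ has weight $2^{-k}$.

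Hence $c_{2k}$ converges in the weighted metric to a set $c$ of finite weight, and $c_{2k+1}\to\iota^{-1}c$. For $Jz=\iota z\triangle c$, we get $f_{2k}\to J$ on $Z$ and $f_{2k+1}\to J^{-1}$ on $Z'$. So $J$ is an equivalence and $\pi'J=\pi$.

(2) Let $J$ be an equivalence. Fix $z,z'\in Z_n$ and a rational $\varepsilon\in(0,1]$. Extend $A_n$ by a wall $e$ of weight $\varepsilon$ and the single point $z_1=z\cup\{e\}$, realized at $\pi z$. Label $S=z_1\triangle z'$ by an interval of length less than $\varepsilon$ containing $d(\pi z,\pi z')$. Let the other new labels be $\mathbb R$. No other pair of points has difference $S$, so this is a realized frame. By richness we may regard it as part of the chain.

The points $Jz_1$ and $Jz'$ have difference $\iota S$, and so do their truncations to $W'_m$ for large $m$. Thus $d'(\pi'Jz_1,\pi'Jz')$ lies in the closure of $\ell(S)$. Moreover $d'(\pi'Jz_1,\pi'Jz)\le\varepsilon$. Letting $\varepsilon\to0$ gives
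$$d'(\pi'Jz,\pi'Jz')=d(\pi z,\pi z').$$
The sets $\pi(Z)$ and $\pi'(JZ)$ are dense, so $X$ and $X'$ are isometric. $\square$

### Proof of Theorem 2.1

For $z\subseteq\mathbb N$, let $z^*\subseteq V$ be the graph of its indicator function. A rich chain determines the following families of finite subsets of $V$, which we list in a fixed order as $\mathcal F_1,\mathcal F_2,\dots$:

- for each rational $t$, the sets $\{e\}\times\{0,1\}$ with $w(e)=t$;
- for each possible label $I$, the sets $S\times\{0,1\}$ with $\ell(S)=I$;
- the finite sets contained in $z^*$ for some $z\in Z$.

A permutation $h$ of $V$ carries every $\mathcal F_i$ onto $\mathcal F_i'$ exactly when it has the form
$$h(e,b)=(\iota e,\ b+1_c(\iota e)\bmod 2),$$
where $\iota$ preserves weights and labels, and $z\mapsto\iota z\triangle c$ maps $\widehat Z$ onto $\widehat Z'$.

Let $\sigma_X$ be the average of two probability measures. The first is purely atomic, with atoms exactly the sets $F\times\{i\}$ for $\emptyset\ne F\in\mathcal F_i$. The second is the nonatomic law of a random subset of $V\times\{0\}$, in which independently each $((e,0),0)$ is included with probability $\frac12$ and each $((e,1),0)$ with probability $\frac12+\frac14\sqrt{w(e)}$. The map $X\mapsto\sigma_X$ is Borel.

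A permutation matches the classes of the atomic parts exactly when it has the form above. By Kakutani's theorem on product measures [Ka], it then matches the classes of the nonatomic parts exactly when $w'(c)<\infty$. So $\sigma_X\approx\sigma_{X'}$ if and only if the chains are equivalent. Apply Proposition 2.3. $\square$

### Proof of Theorem C

A Polish group $G$ is a closed subgroup of $\operatorname{Iso}(X)$, where $X$ is its completion in a compatible left-invariant metric bounded by $1/2$. Take a rich chain for $X$ and put
$$H=\{J\in\operatorname{Iso}(\overline Z):\ \pi J=g\pi\text{ for some }g\in G\}.$$
Since $\pi$ is continuous with dense range, $J\mapsto g$ is a well-defined continuous homomorphism. The group $H$ is closed: if $J_k\to J$, then the corresponding $g_k$ and $g_k^{-1}$ converge pointwise.

Proposition 2.3(1), applied to the realizations $g\pi$ and $\pi$, shows that $H\to G$ is onto. It is open by the open mapping theorem.

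Finally, $\overline Z$ embeds isometrically in $\ell^1$, so the kernel $e^{-w(z\triangle z')}$ is positive definite. The associated representation embeds $\operatorname{Iso}(\overline Z)$ topologically in the unitary group of a separable Hilbert space. A Polish subgroup of a Polish group is closed. $\square$

## 3. From measure classes to group actions

**Theorem 3.1.** *There are a countable locally finite group $\Gamma$, a standard probability space $(Y,\nu)$, and a weakly continuous map $\sigma\mapsto a_\sigma$ from the compact space of probability measures on $\mathcal C$ to ergodic $\Gamma$-actions on $Y$, such that $\sigma\approx\sigma'$ if and only if $a_\sigma\cong a_{\sigma'}$.*

### Registers and gates

Let $M=V\sqcup\mathbb N\sqcup(V\times\mathbb N)$. Define $s,t:M\to M$ by $s(v,k)=v$ and $t(v,k)=k$, with both maps equal to the identity on $V\sqcup\mathbb N$. Let $\mathcal R=\mathbb F_2^M$, a compact ring with Haar measure. We call the coordinates $r_i$ of $\mathcal R^{\mathbb N}$ *registers*.

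Given a sequence $P=(P_l)$ of subsets of $V\times\mathbb N$, the *gates* are the measure-preserving involutions of $\mathcal R^{\mathbb N}$ that add to a register $r_i$ one of
$$r_j,\qquad r_jr_k,\qquad r_j\circ s,\qquad r_j\circ t,\qquad 1_{P_l},$$
where $i,j,k$ are distinct. Let $\Gamma_0$ be the free group on the names of the gates, modulo the words that act trivially for every $P$.

This group is locally finite. A word in a fixed finite set of gates changes only finitely many registers. It replaces each by a multilinear $\mathbb F_2$-polynomial in the expressions $r$, $r\circ s$, $r\circ t$, where $r$ ranges over the registers and indicators involved. There are only finitely many such polynomials.

Three additions swap two registers, so $\Gamma_0$ contains all finitary permutations of the registers.

**Lemma 3.2.** *Every isomorphism between the $\Gamma_0$-actions defined by $P$ and $P'$ acts on each register by $r\mapsto r\circ h^{-1}$. Here $h$ is a permutation of $M$ that preserves $V$ and $\mathbb N$ and satisfies $h(v,k)=(hv,hk)$ and $hP_l=P'_l$.*

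*Proof.* The $i$-th output register is invariant under the finitary permutations fixing $i$. By the Hewitt–Savage law it equals $\varphi(r_i)$, and $\varphi$ does not depend on $i$. The same applies to the inverse isomorphism, so $\varphi$ is an automorphism of the measure space $\mathcal R$.

The first gate gives $\varphi(r+r')=\varphi(r)+\varphi(r')$ almost everywhere. Comparing Fourier coefficients shows that $\chi\circ\varphi$ is a.e. a character for every character $\chi$, and likewise for $\varphi^{-1}$. So we may take $\varphi$ to be a continuous group automorphism.

The other gates now show, first almost everywhere and then everywhere, that $\varphi$ is multiplicative, commutes with composition by $s$ and $t$, and sends $1_{P_l}$ to $1_{P'_l}$. A continuous ring automorphism permutes the indicators of points, and is therefore induced by a permutation $h$ of $M$. This $h$ commutes with $s$ and $t$. It preserves $V\times\mathbb N$, which is the set moved by $s$. The assertions follow. $\square$

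### The actions

Identify $\mathcal C$ with the middle-thirds Cantor set, and let $Q_\sigma:[0,1]\to\mathcal C$ be the quantile function of $\sigma$. Let $\Omega$ be the Poisson space over $[0,1]\times(0,\infty)$ with Lebesgue intensity. List the points $(u_k,t_k)$ of $\omega\in\Omega$ by increasing second coordinate, and set
$$c_k(\omega)=Q_\sigma(u_k),\qquad P_l(\omega)=\{(v,k):(v,l)\in c_k(\omega)\}.$$
The $c_k$ are independent with law $\sigma$.

The group $\Gamma_0$ acts on $\Omega\times\mathcal R^{\mathbb N}$, fixing $\omega$ and using $P(\omega)$ on the fibre. Write this space as $Y_0\times Y_1$, where
$$Y_0=(\mathbb F_2^V)^{\mathbb N},\qquad Y_1=\Omega\times(\mathbb F_2^{M\setminus V})^{\mathbb N}.$$
The action is a skew product over an ergodic action on $Y_0$. It therefore extends diagonally to $Y=Y_0\times Y_1^{\mathbb N}$. The finitary symmetric group $S_{\rm fin}$ also acts on $Y$, by permuting the copies of $Y_1$. Let $a_\sigma$ be the resulting action of $\Gamma=\Gamma_0\times S_{\rm fin}$.

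By Hewitt–Savage, the $S_{\rm fin}$-invariant functions are the functions on $Y_0$. Hence $a_\sigma$ is ergodic. If $\sigma_n\to\sigma$, then $Q_{\sigma_n}\to Q_\sigma$ almost everywhere, so $a_{\sigma_n}\to a_\sigma$ weakly.

### Proof of Theorem 3.1

Suppose $h_*\sigma$ is equivalent to $\sigma'$. The map $(u,t)\mapsto Q_\sigma(u)$ has nonatomic fibres of infinite measure. By Rokhlin's theorem on measurable partitions, it is isomorphic to the projection of $(\mathcal C\times(0,\infty),\sigma\times\mathrm{Leb})$ onto $\mathcal C$. The same holds for $\sigma'$. The map
$$(c,t)\mapsto\Big(hc,\ t\,\frac{dh_*\sigma}{d\sigma'}(hc)\Big)$$
carries $\sigma\times\mathrm{Leb}$ to $\sigma'\times\mathrm{Leb}$.

We obtain an automorphism $\psi$ of $\Omega$ and measurably varying permutations $\kappa_\omega$ of $\mathbb N$ with $c'_{\kappa_\omega k}(\psi\omega)=hc_k(\omega)$. Permuting $M$ by $h$, $\kappa_\omega$ and $h\times\kappa_\omega$ gives a $\Gamma_0$-isomorphism on $Y_0\times Y_1$ whose $Y_0$-component is independent of $\omega$. Using it on every copy of $Y_1$ gives $a_\sigma\cong a_{\sigma'}$.

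Conversely, an isomorphism $a_\sigma\cong a_{\sigma'}$ preserves the $\sigma$-algebras of invariant sets of $S_{\rm fin}$ and of the stabilizer of one index. These correspond to $Y_0$ and $Y_0\times Y_1$. So it induces a $\Gamma_0$-isomorphism of $\Omega\times\mathcal R^{\mathbb N}$ preserving the factor $Y_0$.

The $\Gamma_0$-invariant sets of this space are the sets depending only on $\omega$. The isomorphism thus has the form $(\omega,r)\mapsto(\psi\omega,\Psi_\omega r)$. By Lemma 3.2, $\Psi_\omega$ is induced by a permutation $h_\omega$ of $M$. Since the factor $Y_0$ is preserved, $h_\omega|_V$ is almost surely a fixed permutation $h$. Therefore, almost surely,
$$\{c'_k(\psi\omega):k\in\mathbb N\}=\{hc_k(\omega):k\in\mathbb N\}.$$
A Borel set is $\sigma$-null exactly when it almost surely contains no $c_k$. Hence $h_*\sigma$ is equivalent to $\sigma'$. $\square$

## 4. From group actions to transformations

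Theorem A follows from Theorems 2.1 and 3.1 together with the next result, whose proof occupies §§4–6.

**Theorem 4.1.** *Let $\Gamma$ be a countable locally finite group, and let $\mathcal A$ be a weakly compact set of ergodic $\Gamma$-actions on $(Y,\nu)$. There are Borel maps $a\mapsto f_a$ and $a\mapsto K_a$ on $\mathcal A$, with values as in Theorem A, such that*
$$a\cong b\iff f_a\cong f_b\iff f_a\sim f_b\iff K_a\cong K_b\iff K_a\sim K_b.$$

We build a fixed base system with coordinates $z_1,z_2,\dots$. Along an orbit, $z_n$ cycles through its values at a speed set by $z_{n+1}$. The possible speeds are so different that a Kakutani equivalence must preserve all but finitely many coordinates. It then preserves a $\Gamma$-valued cocycle, from which we recover the action.

### Parameters

Write $\Gamma=\bigcup_{n\ge1}\Gamma_n$ as an increasing union of finite groups. Choose increasing integers $N_n\ge16^n$ divisible by $|\Gamma_n|$. Let $D_n=\mathbb Z/N_n$, represented by $\{1,\dots,N_n\}$. Choose maps $\gamma_n:D_n\to\Gamma_n$ whose fibres all have the same size.

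Let $\Sigma=\prod D_n$ with Haar measure, and regard $E_n=D_1\times\dots\times D_n$ as a subgroup of $\Sigma$. Choose a bijection $e_n:\mathbb Z/|E_n|\to E_n$ such that the $n$-th coordinate of $e_n(k)$ is $k\bmod N_n$.

Put $q_1=1$ and $\alpha_1=0$. Given $q_n$, set
$$r_n(j)=q_n|E_n|N_n^{\,j}\quad(j\in D_{n+1}),\qquad L_n=r_n(N_{n+1}).$$
Let $q_{n+1}$ be any positive multiple of $2N_{n+1}L_nq_n$, and let $\alpha_{n+1}=\alpha_n+1/q_{n+1}$. The multiples are chosen in §6; until then they are arbitrary. Every prime dividing $q_{n+1}$ divides $q_{n+1}/q_n$, so $\alpha_{n+1}$ has exact denominator $q_{n+1}$.

Let $\alpha=\lim\alpha_n$, $\beta_n=\alpha-\alpha_n$, and $\rho_n(j)=1/(r_n(j)\beta_n)$. Since $1<q_{n+1}\beta_n<2$,
$$N_{n+1}q_n\le\rho_n(j)\le q_{n+1}/N_n,\qquad \rho_n(j)\ge N_n\rho_n(j')\ \text{ if }j<j'.\tag{4.1}$$
The *$n$-cells* are the arcs $[k/L_n,(k+1)/L_n)$ of $\mathbb T$.

### The transformation $T_a$

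For $(\theta,z)\in\mathbb T\times\Sigma$, put
$$v_n(\theta,z)=e_n(\lfloor r_n(z_{n+1})\theta\rfloor),\qquad u_n(z)=\gamma_1(z_1)\cdots\gamma_n(z_n).$$
If $z$ and $z'$ agree above coordinate $n$, put $c(z',z)=u_n(z')u_n(z)^{-1}$. This is independent of $n$, and is a cocycle on the relation of eventual equality.

Given an action $a$, define automorphisms of $\mathbb T\times\Sigma\times Y$ by
$$h_n(\theta,z,y)=(\theta,z',a(\gamma_n(z'_n))y),\qquad z'=z+v_n(\theta,z).$$
Let $H_n=h_1\cdots h_n$, and let $R_t$ denote rotation of $\theta$ by $t$. Then $h_n$ commutes with $R_{1/q_n}$. Because $h_i$ changes no coordinate of $z$ above $i$,
$$H_n^{-1}(\theta,z,y)=\Big(\theta,\ z-\sum_{i\le n}v_i(\theta,z),\ a(u_n(z))^{-1}y\Big).\tag{4.2}$$

The maps $H_nR_\alpha H_n^{-1}$ and $H_{n-1}R_\alpha H_{n-1}^{-1}$ agree unless $\theta$ and $\theta+\beta_n$ lie in different $n$-cells. As $\sum L_n\beta_n<\infty$, these maps converge in the uniform metric to an automorphism $T_a$. At almost every point they eventually equal $T_a$. By (4.2),
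$$T_a(\theta,z,y)=(\theta+\alpha,\ z',\ a(c(z',z))y),$$
where the base map $B(\theta,z)=(\theta+\alpha,z')$ does not depend on $a$. In particular,
$$a\cong b\ \Longrightarrow\ T_a\cong T_b.\tag{4.3}$$

The same formulas apply to left translation on $\Gamma$ with counting measure. Denote the resulting transformation of $\mathbb T\times\Sigma\times\Gamma$ by $\widetilde B$.

### Segments and runs

An *$n$-segment* of $p=(\theta,z)$ is a finite interval of times $t$ on which $v_i(B^tp)$ is constant for every $i\ge n$. By (4.2), all coordinates $z_i$ with $i\ge n$ are constant on an $n$-segment. If the segment contains $0$ and $t$, then
$$T_a^t(p,y)=H_{n-1}R_{t\alpha}H_{n-1}^{-1}(p,y).\tag{4.4}$$
So, on the segment, the $(z,y)$-coordinates depend only on the $(n-1)$-cell of $\theta+t\alpha$.

Consider an $(n+1)$-segment on which $z_{n+1}=j$, and put $\rho=\rho_n(j)$. Since $r_n(j)\alpha_n\in|E_n|\mathbb Z$, on this segment
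$$v_n(B^tp)=e_n(k_t),\qquad z_n(B^tp)\equiv\text{const}+k_t\pmod{N_n},\qquad k_t=\lfloor r_n(j)\theta+t/\rho\rfloor.\tag{4.5}$$
The level sets of $k_t$ in the segment are called *runs*. They are $n$-segments of length at most $2\rho$. A subinterval of length $l$ meets at most $l/\rho+2$ runs. The number of its points having a given value of $z_n$ is therefore at most
$$2l/N_n+4\rho.\tag{4.6}$$

Call $p$ *$n$-safe* if $\operatorname{dist}(r_i(z_{i+1})\theta,\mathbb Z)>2/\sqrt{N_i}$ for all $i\ge n$. The points that are not $n$-safe have measure at most $\sum_{i\ge n}4/\sqrt{N_i}$, which tends to $0$.

**Lemma 4.2.** *If $p$ is $n$-safe, then $\{t:|t|\le2\rho_n(z_{n+1})/\sqrt{N_n}\}$ is an $n$-segment of $p$. It contains $[-q_n,q_n]$.*

*Proof.* By (4.1), the numbers $2\rho_i(z_{i+1})/\sqrt{N_i}$ lie between $q_i$ and $q_{i+1}$. For $t$ in the stated range, safety therefore gives $v_i(\theta+t\alpha,z)=v_i(\theta,z)$ for all $i\ge n$.

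Write $B^tp=(\theta+t\alpha,z')$. For all large $k$,
$$z'-z=\sum_{i\le k}\big(v_i(\theta+t\alpha,z')-v_i(\theta,z)\big).$$
If $z'$ and $z$ agree above a coordinate $i\ge n$, then the terms of index at least $i$ vanish, so $z'_i=z_i$. Downward induction finishes the proof. $\square$

### Ergodicity

Put $P_n=H_nR_{\alpha_{n+1}}H_n^{-1}$.

**Lemma 4.3.** *We have $P_n\to T_a$ weakly, and $T_a$ has zero entropy. The transformation $\widetilde B$ is ergodic. If $a$ is ergodic, so is $T_a$.*

*Proof.* Fix $0\le t\le q_{n+1}$. By Lemma 4.2 and (4.4), the images of a point under $T_a^t$ and $P_n^t$ have the same $n$-cell and the same $(z,y)$, outside a set of base points of measure at most
$$\varepsilon_n=\sum_{i>n}4/\sqrt{N_i}+L_nq_{n+1}\beta_{n+1}.$$
We have $\varepsilon_n\to0$. Taking $t=1$ gives $P_n\to T_a$. Taking $t=q_{n+1}$ gives $T_a^{q_{n+1}}\to\mathrm{id}$, so $T_a$ is rigid and has zero entropy.

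Now take $Y=\Gamma$. Let $F$ be a function of integral zero that depends only on the $m$-cell, on $z_1,\dots,z_m$ and on $\gamma\in\Gamma$, and vanishes for $\gamma\notin\Gamma_m$. Such functions are dense among the $L^1$ functions of integral zero.

Let $n>m$. Since $L_n$ divides $q_{n+1}$, the average of $F$ over a $P_n$-orbit equals $\int F(H_n(\theta,\zeta,\gamma))\,d\theta$ for some fixed $\zeta$ and $\gamma$. We show that this integral is zero.

For uniform $\theta$, the element $v_n(\theta,\zeta)$ is uniform on $E_n$ and independent of the $(n-1)$-cell, because $L_{n-1}$ divides $q_n$. Over a given cell, $H_{n-1}$ acts by a fixed bijection on $E_n$. So the coordinates $(z_1,\dots,z_n)$ of $H_n(\theta,\zeta,\gamma)$ are uniform and independent of the cell. Given the cell and $z_1,\dots,z_{n-1}$, the last component $u_n(z)\gamma$ is uniform on $\Gamma_n\gamma$. Hence the integral vanishes.

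The comparison in the first paragraph now gives
$$\Big\|\frac1{q_{n+1}}\sum_{0\le t<q_{n+1}}F\circ\widetilde B^t\Big\|_1\le2|\Gamma_m|\,\|F\|_\infty\,\varepsilon_n\longrightarrow0.$$
Every bounded invariant function is thus orthogonal to all such $F$, and is constant.

Finally, if $F$ is $T_a$-invariant, then $(p,\gamma)\mapsto F(p,a(\gamma)y)$ is $\widetilde B$-invariant for almost every $y$. So $F$ is an $a$-invariant function of $y$ alone. $\square$

## 5. Rigidity under Kakutani equivalence

An *$m$-matching* between two orbit intervals is an increasing partial bijection between them such that paired points have the same coordinate $z_m$. Put $\eta_{m,n}=\sum_{i=m}^{n-1}5/N_i$. The next lemma is a version of Feldman's estimate for his patterns.

**Lemma 5.1.** *Let $n\ge m$, and consider an $m$-matching between intervals $I$ and $J$.*

1. *If $I,J$ are $n$-segments with different values of $z_n$, the matching has at most $\eta_{m,n}(|I|+|J|)+q_n$ pairs.*
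2. *If $I,J$ are $(n+1)$-segments, at most $(\eta_{m,n}+1/N_n)(|I|+|J|)+4q_n$ pairs join points with different values of $z_n$.*

*Proof.* Statement (1) is trivial for $n=m$.

Assume (1) for $n$. To prove (2), group the pairs according to the run of $I$ and the run of $J$ that contain them. Since the matching is increasing, different groups span disjoint intervals on each side. The number of groups is at most the total number of runs, which is at most $(|I|+|J|)/(N_nq_n)+4$. Applying (1) to each group with different values of $z_n$ gives (2).

To prove (1) for $n+1$, let $\rho,\rho'$ be the run parameters of $I,J$. We may assume $\rho\ge N_n\rho'$. The partners of different runs of $I$ span disjoint subintervals of $J$. By (4.6), the number of pairs with equal values of $z_n$ is at most
$$\frac{2|J|}{N_n}+4\rho'\Big(\frac{|I|}\rho+2\Big)\le\frac{4(|I|+|J|)}{N_n}+\frac{8q_{n+1}}{N_n}.$$
Add the bound in (2), and use $4q_n+8q_{n+1}/N_n\le q_{n+1}$. $\square$

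Let $S$ be a Bernoulli shift on $\Lambda^{\mathbb Z}$, where $\Lambda$ is countable and may be a single point. For ergodic $a$, the product $U_a=S\times T_a$ is ergodic. We write its points as $x=(\xi,p,y)$, with coordinate functions $z(x)$ and $y(x)$.

For the rest of this section, $a$ and $b$ are ergodic actions, and $\Phi:A\to A'$ is an isomorphism between first-return maps of $U_a$ and $U_b$.

**Proposition 5.2.** *For almost every $x\in A$, we have $z_n(\Phi x)=z_n(x)$ for all large $n$.*

*Proof.* **Setup.** Let $\delta$ be the smaller of the measures of $A$ and $A'$, and let $\varepsilon=\delta/16$. Choose $m$ with $\eta:=\sum_{i\ge m}5/N_i<\delta^2/30$.

Define $F=z_m\circ\Phi$ on $A$, and $F=*$ off $A$. For some $w$, there is a function $F_0$ depending only on $\xi_{-w},\dots,\xi_w$, the $w$-cell of $\theta$, and $(z,y)$, such that $\{F\ne F_0\}$ has measure less than $\varepsilon$.

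Let $G_k$ be the set of $x\in A$ with the following properties. The base points of $x$ and $\Phi x$ are $k$-safe. For every $s\ge k$, during each of the intervals $[-s,0)$ and $[0,s)$:

- the orbit of $x$ visits $A$ at least $\delta s/2$ times, and visits $\{F\ne F_0\}$ at most $\varepsilon s$ times;
- the orbit of $\Phi x$ visits $A'$ at least $\delta s/2$ times.

By the ergodic theorem, $\bigcup G_k$ has full measure in $A$. Fix $k$.

Given $n$, a point $(p,y)$, and values $i\in D_n$ and $j\in D_{n+1}$ with $j>z_{n+1}(p)$, let
$$\mathcal B=\{\xi:\ x=(\xi,p,y)\in G_k,\ \ z_n(\Phi x)=i,\ \ z_{n+1}(\Phi x)=j\}.$$
Put $\rho'=\rho_n(j)$, and let $s$ be the least multiple of $q_n$ with $s\ge\sqrt{N_n}\rho'$. Then $N_{n+1}q_n\le s\le2\sqrt{N_n}\rho'$. Put $\varepsilon'=\varepsilon/(2w+1)$.

We claim that for all large $n$, uniformly in $p,y,i,j$,
$$\mathbb P(\mathcal B)\le e^{-\varepsilon'^2s/2}.\tag{5.1}$$
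Suppose this fails.

**Step 1: matching the Bernoulli coordinates.** The projections of $\mathcal B$ to the coordinates $[-s,0)$ and $[0,s)$ are two subsets of $\Lambda^s$, each of measure greater than $e^{-\varepsilon'^2s/2}$.

The bounded differences inequality [Mc] says that a 1-Lipschitz function on $\Lambda^s$ deviates from its mean by at least $r$, in a specified direction, with probability at most $e^{-2r^2/s}$. Applied to the Hamming distance from the first set, it shows that the two sets are at distance at most $\varepsilon's$.

So there are $\xi,\xi'\in\mathcal B$ with $\xi_t=\xi'_{t+s}$ for all but $\varepsilon's$ values of $t\in[-s,0)$. Put $x=(\xi,p,y)$ and $x'=(\xi',p,y)$.

**Step 2: a large matching.** By (4.1), $s\le2\rho_n(z_{n+1}(p))/\sqrt{N_n}$. Hence $[-s,s]$ is an $n$-segment of $p$, by Lemma 4.2. Also $s\alpha_n\in\mathbb Z$ and $s\beta_n\le2\sqrt{N_n}/r_n(j)\le1/q_n$.

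For $t\in[-s,0)$, both $\theta+t\alpha$ and $\theta+(t+s)\alpha$ are therefore within $1/q_n$ of $\theta+t\alpha_n$. They lie in the same $(n-1)$-cell for all but $3L_{n-1}s/q_n=o(s)$ values of $t$. By (4.4) and Step 1,
$$F_0(U_a^tx)=F_0(U_a^{t+s}x')$$
for all but $\varepsilon s+o(s)$ values of $t\in[-s,0)$.

For large $n$, the same equality holds for $F$ with at most $4\varepsilon s=\delta s/4$ exceptions. So for at least $\delta s/4$ values of $t$, both points lie in $A$ and their $\Phi$-images have the same coordinate $z_m$.

Let $s'=\lceil2s/\delta\rceil\le3s/\delta$. The interval $I=[-s',0)$ of the orbit of $\Phi x$, and the interval $J=[0,s')$ of the orbit of $\Phi x'$, each contain at least $s$ visits to $A'$. Since $\Phi$ conjugates the first-return maps, we obtain an $m$-matching between $I$ and $J$ with at least $\delta s/4$ pairs.

**Step 3: the matching must be small.** For large $n$ we have $s'\le q_{n+1}$, so $I\cup\{0\}$ and $J$ are $(n+1)$-segments. Both have run parameter $\rho'$, and both have $z_n=i$ at time $0$.

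By (4.5), the values of $z_n$ on $I$ have the form $i-l$, and those on $J$ have the form $i+l'$, where
$$0\le l,l'\le s'/\rho'+1\le6\sqrt{N_n}/\delta+1<N_n/2.$$
These agree modulo $N_n$ only if $l=l'=0$. That case accounts for at most $2\rho'\le 2s/\sqrt{N_n}$ pairs. Lemma 5.1(2) bounds the other pairs, so
$$\frac{\delta s}4\le\frac{2s}{\sqrt{N_n}}+\Big(\eta+\frac1{N_n}\Big)\frac{6s}\delta+4q_n\le\frac{\delta s}5+o(s).$$
This is false for large $n$, which proves (5.1).

**Conclusion.** Sum (5.1) over $i,j$ and integrate over $(p,y)$. For large $n$, the set of $x\in G_k$ with $z_{n+1}(\Phi x)>z_{n+1}(x)$ has measure at most $N_{n+1}^2e^{-\varepsilon'^2N_{n+1}/2}$. These bounds are summable.

By Borel–Cantelli, almost every $x\in A$ satisfies $z_n(\Phi x)\le z_n(x)$ for all large $n$. The same argument for $\Phi^{-1}$ gives the reverse inequality. $\square$

**Proposition 5.3.** *If $U_a\sim U_b$, then $a\cong b$.*

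*Proof.* By Proposition 5.2, we may define on $A$
$$g(x)=c(z(\Phi x),z(x)),\qquad \psi(x)=b(g(x))^{-1}y(\Phi x).$$
If $x,x'\in A$ lie on one orbit, so do $\Phi x,\Phi x'$. The cocycle identity then gives
$$\psi(x')=b\big(c(z(x'),z(x))\big)\,\psi(x).$$
Use this identity to extend $\psi$ along orbits to the whole space. For almost every $y$, the function
$$(\xi,p,\gamma)\mapsto b(\gamma)^{-1}\psi(\xi,p,a(\gamma)y)$$
is then invariant under $S\times\widetilde B$.

The map $\widetilde B$ is ergodic and invertible on a nonatomic space, so it is conservative. The product of a mixing probability-preserving transformation with a conservative ergodic one is ergodic [FuW]. Hence the displayed function is a constant $\varphi(y)$. It follows that
$$\varphi\circ a(\gamma)=b(\gamma)\circ\varphi,\qquad y(\Phi x)=b(g(x))\,\varphi(y(x))\quad\text{for a.e. }x\in A.\tag{5.2}$$

Let $N$ be a $b$-invariant null set. Then $\varphi^{-1}N$ is $a$-invariant. By (5.2) it is not conull, so it is null. Thus $\varphi_*\nu\ll\nu$, and ergodicity of $b$ gives $\varphi_*\nu=\nu$.

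In the same way, $\Phi^{-1}$ yields a factor map $\varphi'$ from $b$ to $a$ with $y(x)=a(g(x))^{-1}\varphi'(y(\Phi x))$. Combining this with (5.2) gives $\varphi'\varphi(y(x))=y(x)$ for almost every $x\in A$. The set where $\varphi'\varphi$ is the identity is invariant and has positive measure, so it is conull. Hence $\varphi$ is an isomorphism. $\square$

## 6. Smooth models and $K$-automorphisms

We now finish the proof of Theorem 4.1.

### Diffeomorphisms

Identify $\Sigma\times Y$ with $(\mathbb T,\mathrm{Leb})$ as a measure space, so that $T_a$ acts on $\mathbb T^2$. Fix complete compatible metrics $d_{\rm w}$ on $\operatorname{Aut}(\mathbb T^2,\mathrm{Leb})$ and $d_\infty$ on $\operatorname{Diff}^\infty(\mathbb T^2,\mathrm{Leb})$.

We use a standard fact: the compactly supported area-preserving $C^\infty$ diffeomorphisms of an open rectangle are weakly dense in its group of measure-preserving automorphisms. Indeed, permutations of grid rectangles are weakly dense, and they can be approximated in measure by such diffeomorphisms [AK, FW2].

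The map $h_n=h_n^a$ preserves $\theta$ and commutes with $R_{1/q_n}$. Approximate it on $(0,1/q_n)\times(0,1)$ and extend periodically. This shows that $h_n^a$ is a weak limit of area-preserving diffeomorphisms commuting with $R_{1/q_n}$. Note that $h_n^a$ is continuous in $a$ and does not depend on $q_{n+1}$.

We inductively choose such diffeomorphisms $\tilde h_n^a$, Borel in $a$ and taking finitely many values for each $n$. Put $\tilde H_n^a=\tilde h_1^a\cdots\tilde h_n^a$ and $C_n^a=\tilde H_n^a(H_n^a)^{-1}$. We require
$$d_{\rm w}(C_n^a,C_{n-1}^a)<2^{-n}.\tag{6.1}$$

To achieve this, let $L$ be one of the finitely many values of $\tilde H_{n-1}^a$. For every $a\in\mathcal A$, some area-preserving diffeomorphism $\tilde h$ commuting with $R_{1/q_n}$ satisfies
$$d_{\rm w}\big(L\tilde h(H_n^a)^{-1},\,L(H_{n-1}^a)^{-1}\big)<2^{-n}.$$
This condition is open in $a$. By compactness, finitely many $\tilde h$ suffice, and we take the first one that works.

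Now choose $q_{n+1}$ so large that the diffeomorphisms $f_n^a=\tilde H_n^aR_{\alpha_{n+1}}(\tilde H_n^a)^{-1}$ satisfy $d_\infty(f_n^a,f_{n-1}^a)<2^{-n}$ for all $a$. This is possible because $f_{n-1}^a=\tilde H_n^aR_{\alpha_n}(\tilde H_n^a)^{-1}$ and $\tilde H_n^a$ takes finitely many values.

The limit $f_a=\lim f_n^a$ is an area-preserving $C^\infty$ diffeomorphism, and is Borel in $a$. By (6.1), $C_n^a$ converges to an automorphism $C^a$. Since $f_n^a=C_n^aP_n(C_n^a)^{-1}$, Lemma 4.3 gives $f_a=C^aT_a(C^a)^{-1}$. So $f_a$ is ergodic with zero entropy.

By (4.3) and Proposition 5.3, with $\Lambda$ a single point,
$$a\cong b\ \Rightarrow\ f_a\cong f_b\ \Rightarrow\ f_a\sim f_b\ \Rightarrow\ a\cong b.$$

### $K$-automorphisms

Let $S_2$ be the $(\frac12,\frac12)$-Bernoulli shift on $\{0,1\}^{\mathbb Z}$, and put
$$K_a(\xi,x)=(S_2\xi,\ T_a^{\xi_0}x).$$
This is Borel in $a$. It is a $K$-automorphism by Meilijson's theorem [Me], which is also used in [GK3]. To recall the reason, the transfer operator of the one-sided version eventually sends any function of $x$ and finitely many $\xi_i$ to a function of $x$ alone. On such functions it acts by $F\mapsto\frac12(F+F\circ T_a^{-1})$. The powers of this operator converge strongly to the projection onto constants, so the one-sided version is exact.

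The first-return map of $K_a$ to $\{\xi_0=1\}$ is isomorphic to $S\times T_a$, where $S$ is the Bernoulli shift of the independent geometric gaps between successive ones. This map has entropy $2\log2$. By Abramov's formula, $K_a$ has entropy $\log2$.

By (4.3) and Proposition 5.3,
$$a\cong b\ \Rightarrow\ K_a\cong K_b\ \Rightarrow\ K_a\sim K_b\ \Rightarrow\ a\cong b.$$
This proves Theorem 4.1, and hence Theorem A. $\square$

## 7. The upper bound

**Proposition 7.1.** *Kakutani equivalence of ergodic transformations is Borel reducible to an orbit equivalence relation of the unitary group.*

*Proof.* Let $T$ be ergodic on a fixed nonatomic standard probability space $(X,\mu)$. Let $\hat X=X\times(\mathbb Q\cap[0,1))$, with the product of $\mu$ and counting measure. The group $\mathbb Q$ acts essentially freely on $\hat X$ by
$$\hat T^q(x,u)=(T^{\lfloor u+q\rfloor}x,\ \{u+q\}).$$
This orders each orbit like $\mathbb Q$. Call a nonsingular automorphism of $\hat X$ *monotone* from $T$ to $S$ if, off a null set, it maps $\hat T$-orbits onto $\hat S$-orbits and preserves their order.

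**A monotone map exists exactly when $T\sim S$.** Suppose $\phi$ conjugates the first-return maps to $A$ and $A'$, with return times $n_A$ and $n_{A'}$. Then
$$\hat T^{\,un_A(x)}(x,0)\mapsto\hat S^{\,un_{A'}(\phi x)}(\phi x,0)\qquad(x\in A,\ u\in\mathbb Q\cap[0,1))$$
is monotone.

Conversely, a monotone map sends some set $A\times\{0\}$ of positive measure onto a set $A'\times\{u\}$. It gives a nonsingular conjugacy of the first-return maps. By ergodicity, this conjugacy preserves the normalized measures.

**Encoding by a closed set of operators.** Let $\mathcal P_T$ be the set of measurable partial injections of $\hat X$ of the form $g(p)=\hat T^{q(p)}p$ with $q(p)\ge0$. Identify $\hat X\times\mathbb Q$ with the orbit relation by $(p,r)\mapsto(\hat T^rp,p)$. Acting on the first entry of such pairs, each $g$ defines a partial isometry $V_g$ of the fixed Hilbert space $\mathcal H=L^2(\hat X\times\mathbb Q)$.

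Strong convergence of these operators is equivalent to local convergence in measure of the functions $q$, with values in the discrete set $\mathbb Q_{\ge0}\cup\{\text{undefined}\}$. So $\mathcal V_T=\{V_g:g\in\mathcal P_T\}$ is closed in the unit ball of $B(\mathcal H)$, which is Polish in the strong topology.

The map $T\mapsto\mathcal V_T$ is Borel for the Effros structure. To see this, fix a countable dense ring of sets of finite measure. For each finitely valued partial function $q$ with level sets in this ring, form $p\mapsto\hat T^{q(p)}p$ and discard the points that share their image with another point. The resulting operators are dense in $\mathcal V_T$ and are Borel functions of $T$.

**The encoding is a reduction.** A monotone map $\Phi$ induces the map $\Phi\times\Phi$ on orbit relations. Its Radon–Nikodym derivative depends only on the second entry. The associated unitary therefore sends $V_g$ to $V_{\Phi g\Phi^{-1}}$, and conjugates $\mathcal V_T$ onto $\mathcal V_S$.

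Conversely, suppose a unitary $W$ conjugates $\mathcal V_T$ onto $\mathcal V_S$. The projections in either set are the operators $V_{\mathrm{id}_A}$. So $W$ induces an automorphism of the measure algebra of $\hat X$, which is given by a nonsingular automorphism $\Phi$.

For $q\ge0$, write $WV_{\hat T^q}W^*=V_g$ with $g\in\mathcal P_S$. Comparing the actions on projections gives $g=\Phi\hat T^q\Phi^{-1}$. The same argument applies to $W^*$, so $\Phi$ is monotone.

Thus $T\sim S$ if and only if $\mathcal V_T$ and $\mathcal V_S$ are unitarily conjugate. $\square$

**Proof of Theorem B.** Isomorphism is the orbit equivalence relation of the conjugation action of $\operatorname{Aut}(\mu)$. Together with Proposition 7.1, this shows that both relations reduce to $E_{\rm grp}$. Theorem A gives the reverse reductions, including those for the two subclasses. Orbits of Borel actions of Polish groups are Borel [Ke, Theorem 15.14], so Proposition 7.1 also shows that every Kakutani class is Borel. $\square$
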